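\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\Z}{\mathbb Z}
\newcommand{\tZ}{\widetilde{\mathbb Z}}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\bP}{\mathbf P}
\newcommand{\bE}{\mathbf E}
\newcommand{\one}{\mathbf 1}
\newcommand{\CC}{\mathcal C}
\newcommand{\KK}{\mathcal K}
\newcommand{\LL}{\mathcal L}
\newcommand{\II}{\mathcal I}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\capa}{cap}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title{On the correlation length of the metric graph Gaussian free field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the bounded clusters of the Gaussian free field on the metric graph of $\Z^d$ above a level $a$ close to the critical level $0$. For every $d\ge4$ we prove matching upper and lower bounds on their two-point function and on the tail of their radius, valid at all distances. The correlation length is of order $|a|^{-2/(d-2)}$ for $d=4,5$, of order $|a|^{-1/2}(\log(1/|a|))^{1/4}$ for $d=6$, and of order $|a|^{-1/2}$ for $d\ge7$. The proof treats the unbounded cluster as a local set that is small but not thin.
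\end{abstract}

\maketitle

\section{Introduction}

The Gaussian free field (GFF) on the metric graph of $\Z^d$ is obtained from the discrete GFF by running a Brownian bridge along each edge. Its level sets form a strongly correlated percolation model, which Lupu \cite{Lup} related to loop soups and random interlacements. For $d\ge3$ the critical level is $0$, and much is known at this level. The two-point function is explicit \cite{Lup}. The one-arm probability was determined up to constants by Cai and Ding \cite{CD23,CD24} for $d\ne6$, and recently by Gao \cite{Gao} for $d=6$; see also \cite{RSZ}.

Less is known when the level $a$ is small but not zero. One expects a correlation length $\xi(a)$ below which bounded clusters look critical, and above which they are very rare. Weinrib's criterion \cite{Wei} predicts that it is of order $|a|^{-2/(d-2)}$ in low dimensions. Drewitz, Pr\'evost and Rodriguez \cite{DPR23} conjectured that the exponents of the model follow this prediction up to $d=6$ and take their mean-field values from there on. They identified the correlation length for $d=3$ and, up to logarithmic factors, for $d=4$ \cite{DPR23,DPR26}. Here we determine it up to constants for every $d\ge4$.

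\subsection{Definitions}

Let $\tZ^d\subset\mathbb R^d$ be the union of the unit segments joining neighbouring points of $\Z^d$. We write $|\cdot|$ for the supremum norm, $B_R=\{x\in\Z^d:|x|\le R\}$ and $\partial B_R=\{x\in\Z^d:|x|=R\}$. Let $G$ be the Green's function of the random walk $X$ that jumps across each edge at rate $1$. The GFF $\Gamma$ is the centred Gaussian field with covariance $G$ on $\Z^d$, interpolated on the edges by independent standard Brownian bridges.

Let $\KK^a$ be the connected component of $0$ in $\{\Gamma>a\}$, which is empty if $\Gamma_0\le a$. The truncated two-point function and one-arm probability are
\[
\tau_a(x)=\P(x\in\KK^a,\ \KK^a\text{ bounded}),\qquad
\theta_a(R)=\P(\KK^a\cap\partial B_R\ne\emptyset,\ \KK^a\text{ bounded}).
\]
Throughout, $d\ge4$, the constants $c,C\in(0,\infty)$ depend only on $d$, and $\asymp$ means equality up to such constants. For real $R\ge1$ put
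\[
\rho(R)=\begin{cases}R^{(d-2)/2}&d=4,5,\\ R^2(1+\log R)^{-1/2}&d=6,\\ R^2&d\ge7.\end{cases}
\]
The critical results quoted above say that $\tau_0(x)\asymp|x|^{2-d}$ and $\theta_0(R)\asymp1/\rho(R)$. For $0<|a|\le1$, define $\xi=\xi(a)\ge1$ by
\[
\rho(\xi)=1/|a|.
\]
We will often use that, for $1\le r\le R$,
\begin{equation}\label{eq:rho}
R/r\le\rho(R)/\rho(r)\le(R/r)^2,\qquad \rho(R)^2\le R^{d-2}.
\end{equation}

\subsection{Results}

Our main result is that $\xi$ is the correlation length on both sides of the critical level.

\begin{thm}\label{thm:main}
Let $d\ge4$ and $0<|a|\le1$.
\begin{enumerate}
\item For all $x\in\Z^d\setminus\{0\}$,
\[
c\,|x|^{2-d}e^{-C|x|/\xi(a)}\le\tau_a(x)\le C\,|x|^{2-d}e^{-c|x|/\xi(a)}.
\]
\item For all integers $R\ge1$,
\[
\frac{c}{\rho(R)}\,e^{-CR/\xi(a)}\le\theta_a(R)\le\frac{C}{\rho(R)}\,e^{-cR/\xi(a)}.
\]
\end{enumerate}
\end{thm}

\begin{cor}\label{cor:main}
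Let $d\ge4$ and $0<|a|\le1/2$. The mass $m(a)=-\lim_n n^{-1}\log\tau_a(ne_1)$ exists. Together with the susceptibility $\chi(a)=\sum_x\tau_a(x)$, it satisfies
\[
\frac1{m(a)}\asymp\chi(a)^{1/2}\asymp
\begin{cases}|a|^{-2/(d-2)}&d=4,5,\\ |a|^{-1/2}\,(\log(1/|a|))^{1/4}&d=6,\\ |a|^{-1/2}&d\ge7.\end{cases}
\]
\end{cor}

Thus the correlation length and susceptibility exponents are $2/3$ and $4/3$ for $d=5$, and $1/2$ and $1$ for $d\ge6$, with explicit logarithmic corrections for $d=6$.

To our knowledge, the best previous upper bound on $\tau_a(x)/\tau_0(x)$ for $d\ge5$ was $\exp(-ca^2|x|)$ \cite[Theorem 1.4]{DPR23}; see also \cite{DW}. This only bounds the correlation length by $Ca^{-2}$. For $d=4$ it was $C\exp(-c|a||x|/\log(1/|a|))$ \cite[Theorem 1.2]{DPR26}, and the lower bounds of \cite{DPR23} do not match it. Lower bounds on $\chi$ were obtained from volume estimates in \cite{DPR24}, and for $d=4,5$ Corollary \ref{cor:main} shows that they are sharp. The recent papers \cite{Gao,RSZ} perturb the field by a mass and do not change the level. Changing the level is proposed in \cite{RSZ} as a possible route to off-critical results, but is not pursued there.

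Our starting point is an idea of Sep\'ulveda \cite{Sep}. He builds a local set of the continuum GFF by following the conditional mean of the field in each dyadic cube. This mean evolves as a Brownian motion, and the cube is discarded when the motion first reaches a given level. The $t^{-1/2}$ tail of the first passage time makes the set small, and yet the set is not thin: it carries a part of the field with non-zero mean.

We apply this mechanism to the unbounded cluster $A$ of $\{\Gamma\ge-a\}$, $a>0$. This local set carries a non-negative field $\nu$ of mean $a$. Positivity forces the same first passage bound in every cube, which limits the probability that a random walk meets $A$. In turn, that probability controls the covariance of $\nu$, so the second moment method gives a matching lower bound. We conclude that a walk first meets $A$ after a time of order $\xi^2$. The exponents $1+d/2$ and $d-2$ of \cite{Sep} compete in the second moment, and they coincide for $d=6$. In that dimension the first passage bound also yields a recursion across dyadic scales, which produces the logarithm.

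Several other ingredients come from earlier work. First passage laws for explorations of the metric graph GFF go back to Lupu and Werner \cite{LW} and to Ding and Wirth \cite{DW}. The set $A$ is a first passage set in the sense of Aru, Lupu and Sep\'ulveda \cite{ALS}. Bounding $\tau_a$ by means of a walk killed on obstacles is the approach of \cite{DPR26}, where the obstacles are pieces of interlacement trajectories. Lemma \ref{lem:SL} rests on a harmonic representation from \cite{CD24} and has massive analogues in \cite{Gao,RSZ}. The factor $(\log R)^{-1/2}$ for $d=6$ appears in an escape estimate for critical clusters in \cite{Gao}.

Section \ref{sec:prelim} contains the preliminaries and the first passage bound. Section \ref{sec:hit} estimates the probability that the walk meets $A$. We prove the upper bounds of Theorem \ref{thm:main} in Section \ref{sec:upper} and the lower bounds in Section \ref{sec:lower}, and end with some comments. No critical one-arm estimate is assumed.

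\section{Preliminaries}\label{sec:prelim}

\subsection{Brownian motion on the metric graph}

Brownian motion on $\tZ^d$, observed at the vertices and timed by its local time there, is the walk $X$ (see \cite[Section 2]{Lup}). We always use this clock. Let $P_x$ be its law started from $x$, and let $\gamma[s,t]\subset\tZ^d$ be the set of points visited between times $s$ and $t$. The path consists of the edges crossed by $X$ and of a Poisson process of incomplete excursions, made while $X$ waits at a vertex. In particular it is reversible.

Let $p_t(x,y)=p_t(y-x)$ be the heat kernel of $X$, and let $H_r$ be the hitting time of $\partial B_r$. We use the standard bounds
\begin{equation}\label{eq:heat}
\begin{gathered}
p_t(x)\le C(1+t)^{-d/2},\qquad p_t(x)\ge ct^{-d/2}\quad(t\ge1,\ |x|\le3\sqrt t),\\
P_0(H_r\le t)\le Ct/r^2,\qquad G(v,w)\le C(1+|v-w|)^{2-d}\quad(v,w\in\tZ^d).
\end{gathered}
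\end{equation}
For a closed set $F\subset\tZ^d$ and vertices $x,y$, put
\[
p^F_t(x,y)=P_x(X_t=y,\ \gamma[0,t]\cap F=\emptyset),\qquad G_F(x,y)=\int_0^\infty p_t^F(x,y)\,dt.
\]
Then $G_F$ is the covariance of the GFF off $F$, that is, of the GFF with zero boundary condition on $F$.

A compact set $K\subset\tZ^d$ has an equilibrium measure $e_K$ of total mass $\capa(K)$, and $Ge_K(x)$ is the probability of ever hitting $K$ from $x$. Moreover $1/\capa(K)$ is the minimum of $\iint G\,d\mu\,d\mu$ over probability measures $\mu$ on $K$.

\subsection{The unbounded cluster as a local set}

Let $\LL$ be the loop soup of intensity $1/2$ on $\tZ^d$ and $\Lambda$ its occupation field. Let $\CC(x)$ be the loop cluster of the vertex $x$, and $\CC=\CC(0)$. We replace a cluster by its closure whenever a compact set is needed. We use the following known facts.

\begin{enumerate}
\item[a)] \cite{Lup} All clusters of $\LL$ are bounded. Let $F$ be closed, possibly empty, with locally finite boundary, and let $\Lambda^F$ be the occupation field of the loops that avoid $F$. Give independent uniform signs to the clusters of these loops. Then the signed field $\pm\sqrt{2\Lambda^F}$ is a GFF off $F$, and these clusters are its sign clusters. Two vertices $x,y\notin F$ lie in the same one with probability
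\[
\frac2\pi\arcsin\frac{G_F(x,y)}{\sqrt{G_F(x,x)G_F(y,y)}}.
\]

\item[b)] (Strong Markov property \cite[Section 3]{Lup}.) Let $\psi$ be a GFF off $F$. Let $K$ be a random compact set with finitely many components, such that $\{K\subset O\}$ is determined by $\psi|_O$ for each open set $O$. Given $(K,\psi|_K)$, the field outside $F\cup K$ is the harmonic extension of its boundary values plus a GFF off $F\cup K$.

\item[c)] (Signed isomorphism \cite{Lup,Szn,DPR22}.) For $a>0$, let $\II$ be the random interlacement on $\tZ^d$ at level $a^2/2$, independent of $\LL$. It is the trace of a stationary Poisson process of unbounded trajectories. Its occupation field $\ell$ has mean $a^2/2$, and $\P(\II\cap K=\emptyset)=\exp(-a^2\capa(K)/2)$ for compact $K$. Let $A$ be the closure of the union of $\II$ and of the clusters that meet it. The field equal to $\sqrt{2(\Lambda+\ell)}$ on $A$, and to $\pm\sqrt{2\Lambda}$ with independent uniform signs on the other clusters, has the law of $\Gamma+a$.

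\item[d)] (FKG inequality.) Increasing functions of $\Gamma$ are positively correlated \cite{Pitt}. So are increasing functions of the Poisson process of loops and trajectories \cite[Theorem 20.4]{LP}.
\end{enumerate}

From now on $0<a\le1$, and $\Gamma$ is realised as in c). The set $A$ is stationary, and a vertex $x$ lies in $A$ exactly when $\CC(x)$ meets $\II$.

If $0\in A$, then $\KK^{-a}$ is unbounded. If $0\notin A$, then according to its sign, $\CC$ is the component of $0$ either in $\{\Gamma>-a\}$ or in $\{-\Gamma>a\}$. As $-\Gamma$ has the law of $\Gamma$, this gives the known formulas (see \cite{DPR22,DPR23})
\begin{equation}\label{eq:tilt}
\begin{aligned}
\tau_{\pm a}(x)&=\tfrac12\P(x\in\CC,\ 0\notin A)=\tfrac12\E\big[e^{-a^2\capa(\CC)/2};\,x\in\CC\big],\\
\theta_{\pm a}(R)&=\tfrac12\P(\CC\cap\partial B_R\ne\emptyset,\ 0\notin A)=\tfrac12\E\big[e^{-a^2\capa(\CC)/2};\,\CC\cap\partial B_R\ne\emptyset\big].
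\end{aligned}
\end{equation}
Both quantities are therefore even in $a$ and non-increasing in $|a|$, and it suffices to prove Theorem \ref{thm:main} for $a>0$. The same observation gives
\begin{equation}\label{eq:density}
\E\big[1-e^{-a^2\capa(\CC)/2}\big]=\P(0\in A)=1-2\P(\Gamma_0<-a)\le Ca.
\end{equation}
Since $\KK^a$ is a.s.\ bounded, d) also gives
\begin{equation}\label{eq:super}
\tau_a(x+y)\ge\tau_a(x)\tau_a(y).
\end{equation}

Now reveal $\II$, then the loops that meet it, then the loops that meet those, and so on. This reveals exactly the loops in $A$. By the restriction property of Poisson processes, the remaining loops form a loop soup in the complement of $A$. Hence, by a),
\begin{equation}\label{eq:local}
\Gamma+a=\nu+\Gamma^A,\qquad \nu:=\sqrt{2(\Lambda+\ell)}\,\one_A\ge0,
\end{equation}
where, given $(A,\nu)$, the field $\Gamma^A$ is a GFF off $A$. In other words, $A$ is a local set. Put
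\[
g(x)=\E[G_A(0,x)].
\]
Taking first and second moments in \eqref{eq:local}, we get
\begin{equation}\label{eq:moments}
\E[\nu_x]=a,\qquad \E[\nu_0\nu_x]=a^2+G(0,x)-g(x).
\end{equation}

\begin{lem}\label{lem:taug}
We have $\tau_a(x)\asymp g(x)$ for all $x\in\Z^d$.
\end{lem}

\begin{proof}
Condition on $A$ and use the arcsine formula in a). Since $G_A(y,y)\le G(0,0)$, we get $\tau_a(x)\ge g(x)/(\pi G(0,0))$. Conversely, distinct clusters have independent signs, so
\[
g(x)=\E[\Gamma^A_0\Gamma^A_x]=\E\big[|\Gamma^A_0\Gamma^A_x|;\,x\in\CC\big]=2\,\E\big[(\Gamma_0-a)^+(\Gamma_x-a)^+;\,x\in\KK^a\big].
\]
The last equality follows, as in \eqref{eq:tilt}, by considering the case where $\CC$ has a negative sign. By d), the right-hand side is at least $2\,\E[(\Gamma_0-1)^+]^2\,\tau_a(x)$.
\end{proof}

\subsection{A first passage bound}

Write $\langle\cdot,\cdot\rangle$ for the scalar product on $\Z^d$. For a finitely supported probability measure $\mu$ on $\Z^d$, let
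\[
\sigma_\mu=\langle\mu,(G-G_A)\mu\rangle\ge0.
\]
Informally, while $A$ is explored, the conditional mean of $\langle\mu,\Gamma+a\rangle$ is a Brownian motion started from $a$, which runs for time $\sigma_\mu$ without becoming negative. The next lemma gives the resulting bound without constructing the exploration.

\begin{lem}\label{lem:fp}
For all $s>0$, we have $\P(\sigma_\mu>s)\le3a/\sqrt s$.
\end{lem}

\begin{proof}
Let $\lambda>0$. Computing $\E[e^{-\lambda\langle\mu,\Gamma+a\rangle}]$ directly, and then through \eqref{eq:local}, gives
\[
\E\big[e^{-\lambda\langle\mu,\nu\rangle-\lambda^2\sigma_\mu/2}\big]=e^{-\lambda a}.
\]
As $\nu\ge0$, it follows that $\E[1-e^{-\lambda^2\sigma_\mu/2}]\le1-e^{-\lambda a}\le\lambda a$. Take $\lambda=s^{-1/2}$ and use $1-e^{-1/2}\ge1/3$.
\end{proof}

\section{A random walk meets the unbounded cluster at scale $\xi$}\label{sec:hit}

Let $\bP$ be the joint law of the objects above and of an independent path started from $0$. Define
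\[
w_t(x)=P_x(\gamma[0,t]\cap A\ne\emptyset),\qquad q(t)=\E[w_t(0)],\qquad
r_t(x)=\bP(X_t=x,\ \gamma[0,t]\cap A\ne\emptyset).
\]
The function $q$ is positive and non-decreasing, and it is subadditive by stationarity. Also,
\begin{equation}\label{eq:r}
\sum_xr_t(x)=q(t),\qquad \int_0^\infty r_t(x)\,dt=G(0,x)-g(x).
\end{equation}

\subsection{Consequences of reversibility}

\begin{lem}\label{lem:rev}
There is a constant $C_1$ such that, for all $t>0$:
\begin{enumerate}
\item[(i)] $2q(t)-q(2t)=\E[w_t(0)^2]$;
\item[(ii)] $r_t(x)\le Cq(t)(1+t)^{-d/2}$ for all $x$;
\item[(iii)] $\sum_{x\in B_N}r_t(x)\ge q(t)/2$ whenever $N\ge C_1\sqrt{t\vee1}$.
\end{enumerate}
\end{lem}

\begin{proof}
Since $A$ is stationary and independent of the path, $A-X_t$ has the law of $A$ and is still independent of the path. Seen from $X_t$, the two halves of $\gamma[0,2t]$ are independent paths of duration $t$. Both of them therefore meet $A$ with probability $\E[w_t(0)^2]$, and (i) follows by inclusion--exclusion.

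For the same reason, the joint law of $A$ and of the path on $[0,t]$ is unchanged if we reverse time and translate both by $-X_t$. By the Markov property,
\[
\bP(X_t=x,\ \gamma[0,t/2]\cap A\ne\emptyset)\le q(t/2)\sup_yp_{t/2}(y).
\]
By reversal the same bound holds with $\gamma[t/2,t]$ in place of $\gamma[0,t/2]$. This proves (ii).

For (iii), condition on $\gamma[0,t]\cap A\ne\emptyset$. Let $\gamma^+$ be the part of this path after its first visit to $A$, and $\gamma^-$ the part before its last visit. If $C_1$ is large, the strong Markov property and \eqref{eq:heat} show that $\gamma^+$ has diameter at most $N/2$ with conditional probability at least $3/4$. By reversal the same is true of $\gamma^-$. These two parts intersect and cover the path, so $|X_t|\le N$ with conditional probability at least $1/2$.
\end{proof}

\subsection{The set $A$ is hard to hit}

\begin{prop}\label{prop:up}
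For all $T\ge1$, we have $q(T)\le Ca\rho(\sqrt T)$.
\end{prop}

\begin{proof}
Let $N=\lceil C_1\sqrt T\rceil$. We measure the presence of $A$ near the cube $B_N$ by
\[
Y=\frac1{T|B_N|}\int_0^T\sum_{x,y\in B_N}(p_t-p^A_t)(x,y)\,dt.
\]
Extending the sum to all $y$ shows that $0\le Y\le|B_N|^{-1}\sum_{x\in B_N}w_T(x)\le1$. By Jensen's inequality, stationarity and Lemma \ref{lem:rev}(i),
\begin{equation}\label{eq:Y2}
\E[Y^2]\le2q(T)-q(2T).
\end{equation}
Each $z\in B_N$ equals $y-x$ for at least $2^{-d}|B_N|$ pairs $x,y\in B_N$. So, by Lemma \ref{lem:rev}(iii) and $q(T)\le2q(T/2)$,
\begin{equation}\label{eq:Y1}
\E[Y]\ge\frac{2^{-d-1}}T\int_0^Tq(t)\,dt\ge2^{-d-3}q(T).
\end{equation}

Let $\mu$ be the uniform probability measure on $B_N$. Then $Y\le T^{-1}|B_N|\,\sigma_\mu\le CT^{(d-2)/2}\sigma_\mu$. With $\delta=aT^{(d-2)/4}$, Lemma \ref{lem:fp} gives $\P(Y>s)\le C\delta/\sqrt s$. After integration,
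\begin{equation}\label{eq:Ytrunc}
\E[Y\wedge s]\le C_2\,\delta\sqrt s\qquad\text{for all }s>0.
\end{equation}

\medskip\noindent\textbf{The case $d\ne6$.}
Take $s=1$ in \eqref{eq:Ytrunc}. Together with \eqref{eq:Y1}, this gives $q(T)\le CaT^{(d-2)/4}$ in every dimension, which is the claim for $d=4,5$. In particular $q(1)\le Ca$. Subadditivity then gives $q(T)\le CaT$, which is the claim for $d\ge7$.

\medskip\noindent\textbf{The case $d=6$.}
Now $\delta=aT$. Since $Y\le Y\wedge s+Y^2/s$, we have $\E[Y]\le C_2\delta\sqrt s+\E[Y^2]/s$. Choosing $\sqrt s=\E[Y]/(2C_2\delta)$ yields $\E[Y^2]\ge c\,\E[Y]^3/\delta^2$. By \eqref{eq:Y2} and \eqref{eq:Y1},
\[
q(2T)\le2q(T)-c\,\frac{q(T)^3}{(aT)^2}.
\]
The positive numbers $v_k=q(2^k)/(a2^k)$ thus satisfy $v_{k+1}\le v_k(1-cv_k^2)$, and hence $v_{k+1}^{-2}\ge v_k^{-2}+2c$. As $v_0\le C$, we get $v_k\le C(1+k)^{-1/2}$. This is the claim for $T=2^k$, and monotonicity of $q$ extends it to all $T\ge1$.
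\end{proof}

\subsection{A second moment estimate}

We now use the mass carried by $A$. Let $Z_T=\int_0^T\nu_{X_t}\,dt$. By \eqref{eq:moments}, $\bE[Z_T]=aT$.

\begin{prop}\label{prop:low}
For all $T\ge1$,
\[
1-q(T)\le\frac{\Var(Z_T)}{(aT)^2}\le\frac C{a\rho(\sqrt T)}.
\]
\end{prop}

\begin{proof}
If the path avoids $A$, then $Z_T=0$, so the first inequality is Chebyshev's. By \eqref{eq:moments} and \eqref{eq:r},
\[
\Var(Z_T)\le2T\int_0^T\!\!\int_0^\infty\sum_xp_s(x)r_t(x)\,dt\,ds.
\]
The sum over $x$ is at most $Cq(t)(1+s+t)^{-d/2}$. Indeed, for $t\le s$ we bound $p_s$ by \eqref{eq:heat}, and for $t>s$ we bound $r_t$ by Lemma \ref{lem:rev}(ii). By Proposition \ref{prop:up}, $q(t)\le Ca\rho(\sqrt{1+s+t})$. The integral in $t$ is therefore at most
\[
Ca\int_{1+s}^\infty\rho(\sqrt v)\,v^{-d/2}\,dv\le Ca\times
\begin{cases}(1+s)^{-(d-2)/4}&d=4,5,\\ (1+s)^{-1}(1+\log(1+s))^{-1/2}&d=6,\\ (1+s)^{2-d/2}&d\ge7.\end{cases}
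\]
The integrals of these three functions over $[0,T]$ are at most $CT^{(6-d)/4}$, $C\sqrt{1+\log T}$ and $C$, respectively. In each case this is at most $CT/\rho(\sqrt T)$. Hence $\Var(Z_T)\le CaT^2/\rho(\sqrt T)$.
\end{proof}

\section{Long clusters are rare (proof of the upper bounds)}\label{sec:upper}

For integers $r\ge1$, let
\[
\pi_a(r)=\bP(\gamma[0,H_r]\cap A=\emptyset).
\]
We first compare the one-arm probability with $\pi_a$, and then show that $\pi_a$ decays exponentially on the scale $\xi$.

\subsection{From the walk to the cluster}

Define the weighted one-arm probabilities
\[
\vartheta_0(R)=\E\big[\sqrt{2\Lambda_0};\,\CC\cap\partial B_R\ne\emptyset\big],\qquad
\vartheta_a(R)=\E\big[\sqrt{2\Lambda_0};\,\CC\cap\partial B_R\ne\emptyset,\ 0\notin A\big].
\]
As in the proof of Lemma \ref{lem:taug}, for $0\le a\le1$ we have
\begin{equation}\label{eq:weight}
\vartheta_a(R)=2\,\E\big[(\Gamma_0-a)^+;\,\KK^a\cap\partial B_R\ne\emptyset\big]\ge c\,\theta_a(R).
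\end{equation}

\begin{lem}\label{lem:SL}
For all integers $r\ge1$, we have $\vartheta_a(2r)\le\pi_a(r)\,\vartheta_0(r)$.
\end{lem}

\begin{proof}
Condition on $A$, and write $\psi=\Gamma^A$. Let $\mathcal N$ be the union of the closures of the negative sign clusters of $\psi$ that meet $\partial B_{2r}$. For $x\in B_r$ put
\[
h(x)=E_x\big[\psi(X_{H_{2r}});\ \gamma[0,H_{2r}]\cap(A\cup\mathcal N)=\emptyset\big].
\]
Every point of $\partial B_{2r}$ where $\psi<0$ belongs to $\mathcal N$, so $h\ge0$.

Apply b) to $\mathcal N\cup\partial B_{2r}$. Since $\psi$ vanishes on $A$ and on the boundary of $\mathcal N$, the conditional mean of $\psi_x$ is $\psi_x\one_{x\in\mathcal N}+h(x)$. As $\psi_x$ is centred,
\[
U(x):=\E[h(x)\mid A]=\E\big[|\psi_x|\one_{x\in\mathcal N}\mid A\big].
\]
In particular $\E[U(0)]=\vartheta_a(2r)/2$. By a), $2U(x)$ is the mean of $\sqrt{2\Lambda^F_x}$ on the event that the loops avoiding $F$ connect $x$ to $\partial B_{2r}$, evaluated at $F=A$. Using all loops can only increase this mean, so $U(x)\le\vartheta_0(r)/2$ for $x\in\partial B_r$.

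Finally, the Markov property of the path at $H_r$ and $h\ge0$ give
\[
h(0)\le E_0\big[h(X_{H_r});\ \gamma[0,H_r]\cap A=\emptyset\big].
\]
Averaging over $\psi$ yields $U(0)\le P_0(\gamma[0,H_r]\cap A=\emptyset)\,\vartheta_0(r)/2$. It remains to average over $A$.
\end{proof}

The next bound is a weighted form of the critical upper bounds of \cite{CD23,CD24,Gao}. We need it as a tool, and at this point its proof is short.

\begin{lem}\label{lem:crit}
For all integers $R\ge1$, we have $\vartheta_0(R)\le C/\rho(R)$.
\end{lem}

\begin{proof}
On $\{0\in A\}$ we have $\sqrt{2\Lambda_0}\le\nu_0$. By \eqref{eq:moments} and Lemma \ref{lem:SL}, for every $a\in(0,1]$,
\[
\vartheta_0(2r)\le a+\pi_a(r)\,\vartheta_0(r).
\]
If $\eps\le1$ and $\eps r^2\ge1$, then \eqref{eq:heat}, Proposition \ref{prop:low} and \eqref{eq:rho} give
\[
\pi_a(r)\le P_0(H_r\le\eps r^2)+1-q(\eps r^2)\le C\eps+\frac C{\eps a\rho(r)}.
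\]
Fix $\eps$ small, then $K$ large, and take $a=K/\rho(r)$. For all large $r$ we have $a\le1$ and $\pi_a(r)\le1/8$. Since $\rho(2r)\le4\rho(r)$,
\[
\rho(2r)\vartheta_0(2r)\le4K+\tfrac12\rho(r)\vartheta_0(r).
\]
So $\rho\vartheta_0$ is bounded along powers of $2$. We conclude by monotonicity of $\vartheta_0$ and \eqref{eq:rho}.
\end{proof}

\subsection{A local event at scale $\xi$}

The set $A$ has long-range correlations, so Proposition \ref{prop:low} cannot simply be iterated. We extract from it a statement about the loops in a box.

For an integer $L\ge1$, let $Q=(-2L,2L)^d$, and consider the clusters formed by those loops of $\LL$ that are contained in $Q$. Let $S$ be the union of such clusters that contain a vertex visited by $X$ before time $H_L$.

\begin{lem}\label{lem:box}
There are constants $M\ge1$ and $c_0>0$ such that, for all $a\in(0,1]$ and $L=\lceil M\xi\rceil$,
\[
\bP\big(\capa(S)\ge c_0a^{-2}\big)\ge c_0.
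\]
\end{lem}

\begin{proof}
Let $T=\xi^2$, so that $a\rho(\sqrt T)=1$. By Proposition \ref{prop:low} and the Paley--Zygmund inequality, $\bP(Z_T>aT/2)\ge c_1$ for some constant $c_1>0$.

Let $\nu'_x=\nu_x$ if $\CC(x)$ meets $x+\partial B_L$, and $\nu_x'=0$ otherwise. We have $\nu_0\le\sqrt{2\Lambda_0}+\sqrt{2\ell_0}$, where $\ell_0$ is independent of $\LL$ and $\E[\sqrt{2\ell_0}]\le a$. By \eqref{eq:weight}, Lemma \ref{lem:crit} and \eqref{eq:rho},
\[
\E[\nu_0']\le\vartheta_0(L)+2a\,\theta_0(L)\le C/\rho(L)\le Ca/M.
\]
Hence $Z'=\int_0^T\nu'_{X_t}\,dt$ satisfies $\bP(Z'>aT/2)\le C/M$. Also $\bP(H_L\le T)\le C/M^2$. We fix $M$ so large that
\[
\bP(Z_T>Z',\ H_L>T)\ge c_1/2.
\]

On this event, $X$ visits before $H_L$ a vertex $x\in A$ whose cluster $\CC(x)$ does not meet $x+\partial B_L$. This cluster lies in $Q$, so it is part of $S$. It meets $\II$ because $x\in A$. Since $S$ is independent of $\II$,
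\[
\bE\big[1-e^{-a^2\capa(S)/2}\big]=\bP(S\cap\II\ne\emptyset)\ge c_1/2.
\]
The left-hand side is at most $c_1/4+\bP(a^2\capa(S)\ge c_1/2)$, so we can take $c_0=c_1/4$.
\end{proof}

\subsection{Exponential decay}

\begin{prop}\label{prop:exp}
For all integers $R\ge1$, we have $\pi_a(R)\le Ce^{-cR/\xi}$.
\end{prop}

\begin{proof}
Take $L$ as in Lemma \ref{lem:box} and let $n=\lfloor R/(5L)\rfloor$. We may assume that $n\ge1$. For $0\le j<n$, let $z_j=X_{H_{5jL}}$. The $j$-th piece of the walk runs from time $H_{5jL}$ until the walk is at distance $L$ from $z_j$. It ends before time $H_{5(j+1)L}\le H_R$. Define $S_j$ as we defined $S$, using the $j$-th piece and the loops contained in $z_j+Q$.

For $i\ne j$, the boxes $z_i+Q$ and $z_j+Q$ are at distance at least $L|i-j|$. Given the walk, the sets $S_j$ are therefore independent, and the conditional law of $S_j-z_j$ depends only on the $j$-th piece translated by $-z_j$. These translated pieces are i.i.d.\ by the strong Markov property. So the variables $\capa(S_j)$ are i.i.d.\ copies of $\capa(S)$. Let $J=\{j:\capa(S_j)\ge c_0a^{-2}\}$. By Lemma \ref{lem:box},
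\[
\bP(|J|<c_0n/2)\le e^{-cn}.
\]

Suppose that $|J|\ge c_0n/2$. Let $\mu$ be the average over $j\in J$ of the normalised equilibrium measures of the sets $S_j$. By \eqref{eq:heat},
\[
\iint G\,d\mu\,d\mu\le\frac1{|J|}\Big(\frac{a^2}{c_0}+CL^{2-d}\sum_{k\ge1}k^{2-d}\Big)\le\frac{Ca^2}n.
\]
Here the series converges because $d\ge4$, and $L^{2-d}\le\xi^{2-d}\le\rho(\xi)^{-2}=a^2$ by \eqref{eq:rho}. Thus $\capa(\bigcup_jS_j)\ge cn/a^2$.

If $\gamma[0,H_R]$ avoids $A$, then $\II$ avoids the cluster of every vertex visited before $H_R$, and in particular it avoids $\bigcup_jS_j$. As $\II$ is independent of the walk and of the loops,
\[
\pi_a(R)\le\bE\Big[\exp\Big(-\frac{a^2}2\capa\Big(\bigcup_jS_j\Big)\Big)\Big]\le2e^{-cn}.
\]
This proves the claim, since $L\le(M+1)\xi$.
\end{proof}

\begin{proof}[Proof of the upper bounds in Theorem \ref{thm:main}]
The cases $|x|=1$ and $R=1$ are trivial. For $|x|\ge2$, apply the Markov property at $H_r$ with $r=\lfloor|x|/2\rfloor$. By \eqref{eq:heat} and Proposition \ref{prop:exp},
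\[
g(x)\le\pi_a(r)\max_{y\in\partial B_r}G(y,x)\le C|x|^{2-d}e^{-c|x|/\xi}.
\]
Lemma \ref{lem:taug} gives the upper bound in (1). For $R\ge2$ and $r=\lfloor R/2\rfloor$, we combine \eqref{eq:weight}, Lemmas \ref{lem:SL} and \ref{lem:crit}, and Proposition \ref{prop:exp} to get
\[
\theta_a(R)\le C\vartheta_a(2r)\le C\pi_a(r)\vartheta_0(r)\le\frac C{\rho(R)}e^{-cR/\xi}.\qedhere
\]
\end{proof}

\section{Long clusters are not too rare (proof of the lower bounds)}\label{sec:lower}

\subsection{The two-point function}

Let $\bar p_t(x)=\E[p_t^A(0,x)]=p_t(x)-r_t(x)$, so that $g=\int_0^\infty\bar p_t\,dt$. The set $A$ is increasing in the loops and trajectories. By d), given the path, the events $\{\gamma[0,t]\cap A=\emptyset\}$ and $\{\gamma[t,t+s]\cap A=\emptyset\}$ are positively correlated. Using stationarity, we obtain
\begin{equation}\label{eq:conv}
\bar p_{t+s}(x)\ge\sum_y\bar p_t(y)\,\bar p_s(x-y).
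\end{equation}

Let $\eps\in(0,1)$, $1\le b\le\eps\xi$ and $t\in[b^2,2b^2]$. By Proposition \ref{prop:up} and \eqref{eq:rho}, $q(t)\le C\rho(b)/\rho(\xi)\le C\eps$. By Lemma \ref{lem:rev}(ii) and \eqref{eq:heat}, we can fix $\eps$ and $c_2\in(0,1)$ such that
\begin{equation}\label{eq:step}
\bar p_t(y)\ge c_2b^{-d}\qquad\text{for }1\le b\le\eps\xi,\quad t\in[b^2,2b^2],\quad|y|\le3b.
\end{equation}

If $\eps\xi<2$, then \eqref{eq:super} gives $\tau_a(x)\ge\tau_1(x)\ge\tau_1(e_1)^{d|x|}\ge e^{-C|x|/\xi}$, which is enough.

Otherwise, let $n=\lceil|x|/(\eps\xi)\rceil$ and $b=|x|/n$, so that $1\le b\le\eps\xi$. Iterate \eqref{eq:conv}, keeping only the intermediate vertices $y_1,\dots,y_{n-1}$ with $|y_i-ix/n|\le b$. There are at least $b^d$ choices for each of them, and all steps have length at most $3b$. By \eqref{eq:step}, $\bar p_{nt}(x)\ge c_2^nb^{-d}$ for $t\in[b^2,2b^2]$. Therefore
\begin{equation}\label{eq:glow}
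g(x)\ge c_2^n\,b^{2-d}\ge c\,|x|^{2-d}e^{-C|x|/\xi}.
\end{equation}
By Lemma \ref{lem:taug}, the lower bound in (1) and the final bound in \eqref{eq:glow} hold for all $a\in(0,1]$.\qed

\subsection{The one-arm probability}

Let $f$ be the indicator function of $B_{2R}\setminus B_R$, and let
\[
W=\sum_xf(x)\,\Gamma^A_x\,\one_{x\in\CC}.
\]
If $W\ne0$, then $0\notin A$ and $\CC$ meets $\partial B_R$. By \eqref{eq:tilt} and the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:CS}
2\theta_a(R)\ge\E[|W|]^2/\E[W^2].
\end{equation}

\medskip\noindent\textbf{The first moment.}
The field $\Gamma^A$ has a constant sign on $\CC$ and independent signs on the other clusters. So $\E[|W|]=\E[\sgn(\Gamma^A_0)\langle f,\Gamma^A\rangle]$, with $\sgn(0)=0$. Given $A$, the field is Gaussian, and hence
\[
\E[|W|]=\sqrt{\frac2\pi}\;\E\Big[\frac{G_Af(0)}{\sqrt{G_A(0,0)}};\,0\notin A\Big]\ge c\sum_xf(x)g(x)\ge cR^2e^{-CR/\xi},
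\]
where the last step uses \eqref{eq:glow}.

\medskip\noindent\textbf{The second moment.}
On $\{0\notin A\}$, apply b) to $\Gamma^A$ and its sign cluster $\CC$. The conditional mean of $\langle f,\Gamma^A\rangle$ is $W$, and its conditional variance is $\langle f,G_{A\cup\CC}f\rangle$. Thus
\[
\E[W^2]=\E\big[\langle f,(G_A-G_{A\cup\CC})f\rangle;\,0\notin A\big].
\]
The kernel $G_A-G_{A\cup\CC}$ counts the paths that avoid $A$ and meet $\CC$, so it is at most $G-G_\CC$. The Markov property at the hitting time of $\CC$ gives $(G-G_\CC)f\le\|Gf\|_\infty\,Ge_\CC$. By symmetry of $G$, and since $\|Gf\|_\infty\le CR^2$,
\[
\langle f,(G-G_\CC)f\rangle\le\|Gf\|_\infty^2\capa(\CC)\le CR^4\capa(\CC).
\]
Finally, the inequality $se^{-s}\le1-e^{-s}$ and \eqref{eq:density} give
\[
\E[\capa(\CC);\,0\notin A]=\E\big[\capa(\CC)e^{-a^2\capa(\CC)/2}\big]\le\frac2{a^2}\,\P(0\in A)\le\frac Ca.
\]
Hence $\E[W^2]\le CR^4/a$.

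\medskip\noindent\textbf{Conclusion.}
By \eqref{eq:CS}, we have $\theta_a(R)\ge c\,a\,e^{-CR/\xi(a)}$ for all $a\in(0,1]$ and $R\ge1$. If $R\ge\xi(a)$, then $a\ge1/\rho(R)$, and the lower bound in (2) follows. If $R<\xi(a)$, let $a'=1/\rho(R)\in(a,1]$, so that $\xi(a')=R$. By monotonicity, $\theta_a(R)\ge\theta_{a'}(R)\ge c/\rho(R)$. This completes the proof of Theorem \ref{thm:main}.\qed

\begin{proof}[Proof of Corollary \ref{cor:main}]
The limit $m(a)$ exists by \eqref{eq:super}, Fekete's lemma and the identity $\tau_{-a}=\tau_a$. Theorem \ref{thm:main}(1) gives $m(a)\asymp1/\xi$, and summing it over $x$ gives $\chi(a)\asymp\xi^2$. Solving $\rho(\xi)=1/|a|$ yields the stated orders.
\end{proof}

\section{Some comments and open questions}

\noindent\textbf{The capacity of long critical clusters.}
By \eqref{eq:tilt}, Theorem \ref{thm:main}(2) is a two-sided estimate for the Laplace transform of the capacity of a critical cluster that reaches distance $R$. Taking $a=1/\rho(r)$ and using Markov's inequality, we get
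\[
\P\big(\capa(\CC)\le\rho(r)^2\ \big|\ \CC\cap\partial B_R\ne\emptyset\big)\le Ce^{-cR/r},\qquad 1\le r\le R.
\]
A capacity bound of this kind is what \cite{RSZ} identifies as the input needed to perturb the level.

\medskip\noindent\textbf{Dimension three.}
The series in the proof of Proposition \ref{prop:exp} diverges when $d=3$. This reflects the true behaviour. In that dimension the decay of $\tau_a(x)/\tau_0(x)$ is governed by $(|x|/\xi)/\log(|x|/\xi)$, with $\xi=a^{-2}$; see \cite{DPR26}.

\medskip\noindent\textbf{Two questions.}
Our estimates hold up to constants, including those in the exponent. We do not know whether $m(a)\xi(a)$ converges as $a\to0$. Our supercritical results also concern only the bounded clusters. It would be interesting to know whether $\xi$ governs the connectivity of the unbounded cluster too, for instance whether $\{\Gamma>-a\}$ percolates in a two-dimensional slab of thickness $C\xi(a)$.

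\end{document}
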